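\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}

\newcommand\CI{\mathcal{C}^{\infty}}
\newcommand\CIc{\mathcal{C}^{\infty}_c}
\newcommand\cA{\mathcal{A}}
\newcommand\cK{\mathcal{K}}
\newcommand\cL{\mathcal{L}}
\newcommand\cO{\mathcal{O}}
\newcommand\db{\overline{\partial}}
\newcommand\MA{\operatorname{MA}}
\newcommand\FS{\operatorname{FS}}
\newcommand\Hilb{\operatorname{Hilb}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Tr{\operatorname{Tr}}
\renewcommand\Re{\operatorname{Re}}

\begin{document}
\title[Quantization of K\"ahler classes]
{Quantization of transcendental K\"ahler classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Finite-dimensional quantum spaces are constructed for an
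arbitrary K\"ahler class on a compact complex manifold, at all large real
levels, with no integrality or projectivity assumption. As for the sections
of an ample line bundle, a single vector space at each level serves for
all the metrics in the class. Off a fixed compact pluripolar set the
Bergman kernels have complete asymptotic expansions and the Toeplitz
matrices realize the Berezin-Toeplitz star product. The Monge-Amp\`ere
energy, the $L^p$ Mabuchi distances, the weak geodesics and the solution of
the Calabi-Yau equation are obtained as limits of the corresponding objects
for Hermitian forms on these spaces.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

If the K\"ahler form $\omega$ of a compact complex manifold $X$ is the
curvature of a holomorphic line bundle $L,$ then $X$ is quantized by the
spaces $H^0(X;L^k).$ Compressing multiplication by functions to these spaces
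gives matrices $T_a$ with
\begin{equation}
T_aT_b\sim\sum_{j\ge0}k^{-j}T_{C_j(a,b)},
\label{i.1}\end{equation}
and the bidifferential operators $C_j$ define a star product (\cite{BG},
\cite{BMS}). The vector space $H^0(X;L^k)$ depends on no metric. So each
K\"ahler form $\omega+dd^c\phi$ determines a Hermitian form on one and the
same space,
\begin{equation}
\phi\longmapsto\Hilb_k(\phi)\in\operatorname{GL}(d_k,\mathbb C)/
\operatorname{U}(d_k),\quad d_k=\dim H^0(X;L^k).
\label{i.2}\end{equation}
Through this map the geometry of the space of K\"ahler metrics is a limit of
the geometry of finite-dimensional symmetric spaces, a fact which underlies
much of the theory of canonical metrics on projective manifolds.

For a class which is not integral there is no such bundle, and $X$ may have
no divisors at all. Melrose \cite{Me} showed that a line bundle defined near
the diagonal of $X^2$ is enough to recover the star product, from an
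algebroid of kernels, but these kernels do not act on a space of sections.
One may instead approximate $k\omega$ by integral forms and use the low
eigenspaces of a Laplacian, as was done by Laeng and by Popovici \cite{Po}.
Such an eigenspace is attached to the metric defining it. Two metrics at
level $k$ differ by a factor $e^{k\phi},$ so sections which are nearly
holomorphic for one need not be so for the other, and this does not give
\eqref{i.2}.

Here both \eqref{i.1} and \eqref{i.2} are extended to every K\"ahler class
on every compact K\"ahler manifold. Spaces $H_k,$ of dimension asymptotic to
$k^n\int\omega^n/n!,$ are defined for all large real $k.$ For every metric in
the class they have the Bergman kernel expansion and the Toeplitz calculus
of the integral case, away from one compact pluripolar set
(Theorem~\ref{t.star}). Determinants converge to the Monge-Amp\`ere energy
(Theorem~\ref{t.energy}). The map \eqref{i.2} is asymptotically isometric
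for all the $L^p$ distances and matrix geodesics converge to Mabuchi
geodesics (Theorem~\ref{t.geod}). Balanced metrics converge to Yau's
solution (Theorem~\ref{t.bal}).

The construction rests on a trivialization of the local line bundle over a
Stein open set with pluripolar complement. Such a complement carries a
`plurisupported' current, which was proposed as a substitute for an ample
divisor by Witt Nystr\"om \cite{WN} and McCleerey \cite{Mc}. Tosatti
\cite{To} records the existence of these currents as unclear and uses
currents supported on null sets instead. Moving the failure of integrality
onto a thin set, in their case a divisor, is also the method of Liu, Ma,
Marinescu and Qin \cite{LMMQ} for Morse inequalities. Once the spaces and the
two estimates of \S\ref{s.spaces} are available, the limit theorems follow
by adapting arguments from the integral case, which are credited where they
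are used.

The spaces $H_k$ involve choices, and their dimension is only shown to agree
with the real-valued index of \cite{Me} to leading order. No rate of
convergence is obtained in the last two sections.

\section{Polarized manifolds}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of complex
dimension $n,$ $dd^c=\frac{i}{2\pi}\partial\db,$ $dV=\omega^n/n!$ and
$\omega_\phi=\omega+dd^c\phi.$ The set of smooth $\phi$ with $\omega_\phi>0$
is denoted $\cK.$ Plurisubharmonic is abbreviated to psh. For bounded
$\omega$-psh functions set
\begin{equation}
\MA(\phi)=\frac{\omega_\phi^n}{\int_X\omega^n},\qquad
E(\phi)=\frac1{(n+1)\int_X\omega^n}\sum_{j=0}^n\int_X\phi\,
\omega_\phi^j\wedge\omega^{n-j},
\label{p.1}\end{equation}
and extend $E$ to all $\omega$-psh functions by decreasing limits. For
continuous $\phi$ let $P\phi$ be the largest $\omega$-psh function not
exceeding $\phi.$

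We use the following facts, none of which requires integrality. The envelope
$P\phi$ is continuous and is a uniform limit of elements of $\cK.$ For
smooth $\phi$ and $v,$
\begin{equation}
\MA(P\phi)=\mathbf 1_{\{P\phi=\phi\}}\frac{\omega_\phi^n}{\int_X\omega^n},
\qquad
\frac{d}{dt}E(P(\phi+tv))\big|_{t=0}=\int_Xv\,\MA(P\phi),
\label{p.2}\end{equation}
see \cite{Be3} and \cite{BB}. Any $\phi_0,\phi_1\in\cK$ are joined by a weak
geodesic $\phi_t$ (\cite{Ch}), which by \cite{DR} is
\begin{equation}
\phi_t=\sup_{\tau\in\mathbb R}\big(t\tau+P\min(\phi_0,\phi_1-\tau)\big),
\quad 0\le t\le1.
\label{p.3}\end{equation}
Let $\nu(\phi_0,\phi_1)$ be the push-forward of $\MA(\phi_0)$ to $\mathbb R$
under the initial velocity of this geodesic. Darvas \cite{Da} shows that its
$p$th absolute moment is the $p$th power of the $L^p$ Mabuchi distance. Its
mean is $E(\phi_1)-E(\phi_0)$ and its first absolute moment is
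$E(\phi_0)+E(\phi_1)-2E(P\min(\phi_0,\phi_1)).$ Applying these two
identities to $\phi_0$ and $\phi_1-\tau$ gives
\begin{equation}
\int(\tau-\lambda)_+\,d\nu(\lambda)=E(\phi_0)-E(P\min(\phi_0,\phi_1-\tau)).
\label{p.4}\end{equation}
Finally, if $\mu$ is a smooth positive probability measure, the
$\omega$-psh functions which maximize $E(u)-\int u\,d\mu$ are exactly Yau's
solutions of $\MA(u)=\mu.$ These lie in $\cK$ and differ by constants
(\cite{BBGZ}).

When $\omega$ is the curvature of a line bundle, the theorems below are
known for the spaces $H^0(X;L^k).$ The Bergman kernel expansion is due to
Tian \cite{Ti}, Catlin \cite{Ca} and Zelditch \cite{Ze}, and the results on
envelopes and energy to Berman \cite{Be2} and Berman and Boucksom \cite{BB}.
Geodesics and distances were treated by Phong and Sturm \cite{PS}, Chen and
Sun \cite{CS}, Berndtsson \cite{Bo} and Darvas, Lu and Rubinstein
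\cite{DLR}. Balanced metrics of the type used here were introduced by
Donaldson \cite{Do}, and their convergence is proved in \cite{BBGZ}.

As a guide, note how the bundle can be removed from that theory. If $s$ is a
non-zero holomorphic section of $L$ then $\rho=-\log|s|^2$ is a proper
potential for $\omega$ on the complement of the divisor of $s.$ Division by
$s^k$ identifies $H^0(X;L^k)$ with the holomorphic functions there which are
$O(e^{k\rho/2}).$ We first find such a function $\rho$ in general, and then
a replacement for the growth condition.

\section{Local line bundles}

A potential $p$ for $\omega$ on an open set makes the trivial bundle, with
metric $e^{-kp},$ into a prequantum bundle for $k\omega$ there. The bundles
$\operatorname{Hom}$ formed from these patch, near the diagonal, to the local
line bundle $\cL^k$ of \cite{Me}. So a potential defined on $D\subset X$
trivializes $\cL^k$ over $D$ for all real $k$ at once. We enlarge the domain
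of a potential step by step, keeping control of its size at the boundary.

\begin{definition} A \emph{partial potential} on an open set $Y\subset X$
is a pair $(\rho,f)$ as follows. The \emph{ceiling} $f\in\CI(Y)$ satisfies
$dd^cf<\omega.$ The function $\rho$ is smooth, with $dd^c\rho=\omega,$ on an
open set $U\subset Y$ and is $+\infty$ elsewhere. The set $\{\rho\le f\}$ is
closed in $Y.$
\end{definition}

The function $\min(\rho,f)$ is then continuous on $Y.$ The first lemma is a
variant of the approximation of currents by divisors due to Duval and Sibony
\cite{DS}. Real coefficients are used so that periods are matched exactly.

\begin{lemma}\label{l.local} Let $B'\Subset B$ be concentric coordinate
balls, $(\rho,f)$ a partial potential on $B$ and $\delta>0.$ There is a
sequence of continuous functions $\rho_m:B'\longrightarrow(-\infty,\infty],$
smooth with $dd^c\rho_m=\omega$ where finite, such that
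\begin{equation}
\begin{gathered}
\rho_m\ge\min(\rho,f)-\delta\text{ on }B',\\
\rho_m=\rho+\Re\ell_m\text{ on }B'\cap\{\rho<f-\delta\},
\end{gathered}
\label{l.1}\end{equation}
where the $\ell_m$ are holomorphic and tend to zero uniformly.
\end{lemma}

\begin{proof} Let $p$ be a potential on $B$ and take a ball $B''$ with
$B'\Subset B''\Subset B.$ The set $\{\rho<f\}$ is Stein, since adding
$1/(f-\rho)$ to a strictly psh exhaustion of $B$ gives a strictly psh
exhaustion of it. Let $W$ be a regular sublevel set of this exhaustion
containing the compact set $Q=\overline{B''}\cap\{\rho\le f-\delta/8\}.$
Then $H^1(W;\mathbb Z)$ is finitely generated and, since $H^1(W;\cO)=0,$ it
has a basis represented by non-vanishing holomorphic functions $g_i.$ So the
pluriharmonic function $u=p-\rho$ can be written
\[
u=\sum_ic_i\log|g_i|^2+\Re F\text{ on }W,\quad c_i\in\mathbb R,\ F\in\cO(W).
\]
Express the vector $c$ as a convex combination of nearby rational vectors.
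This gives a finite sum $u=\sum a_ju_j,$ with $a_j>0$ and $\sum a_j=1,$ such
that $|u_j-u|\le\delta/16$ on $Q$ and $e^{mu_j}=|\tau_j|^2,$
$\tau_j\in\cO(W),$ whenever $m$ is divisible by all the denominators.

Let $\theta,$ $0\le\theta\le1,$ be a smooth function of $f-\rho$ which is $0$
where $f-\rho\le\delta/6$ and $1$ where $f-\rho\ge\delta/4.$ On $B''$
\[
|\tau_j\db\theta|^2\le Ce^{m(p-f+5\delta/16)}.
\]
The weight $m(p-f)$ is psh, so H\"ormander's theorem on $B''$ gives a
solution of $\db w_j=\tau_j\db\theta$ with
$\int|w_j|^2e^{-m(p-f)}\le Ce^{5m\delta/16}.$ The interior estimate for
$\db,$ on balls of radius $1/m,$ loses only a power of $m.$ Hence for large
$m$
\[
|w_j|^2\le e^{m(p-f+\delta/2)}\text{ on }B'.
\]
The functions $\sigma_j=\theta\tau_j-w_j$ are holomorphic and on $B'$
\[
|\sigma_j|^2\le4e^{m(p-\min(\rho,f)+\delta/2)},\qquad
|\sigma_j/\tau_j-1|^2\le e^{-7m\delta/16}\text{ where }\rho<f-\delta.
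\]
Thus \eqref{l.1} holds for $\rho_m=p-m^{-1}\sum a_j\log|\sigma_j|^2,$ with
$\ell_m=-2m^{-1}\sum a_j\log(\sigma_j/\tau_j).$
\end{proof}

To join $\rho_m$ to $\rho$ a Cousin problem must be solved. The natural
domain for it depends on $m,$ so the smallness of $\ell_m$ is of no immediate
use. We therefore apply Lemma~\ref{l.local} twice. The first approximation
fixes the domain, the second cancels the error of the first, and the two are
averaged.

\begin{lemma}\label{l.raise} Let $(\rho,f)$ be a partial potential on $X.$
Let $\chi\ge0$ be smooth, with compact support in a coordinate ball, and
suppose $dd^c(f+2\chi)<\omega.$ Then for each $\delta>0$ there is a partial
potential $(\rho',f+\chi-10\delta)$ on $X$ with
\begin{equation}
|\min(\rho',f)-\min(\rho,f)|\le7\delta\text{ on }X.
\label{l.2}\end{equation}
\end{lemma}

\begin{proof} Write $G_s=\{\rho<f-s\}.$ Choose concentric balls
$B_1\Subset B_2\Subset B_3$ with $\supp\chi\subset B_1,$ and
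$\zeta\in\CIc(B_2),$ $0\le\zeta\le1,$ equal to $1$ near $\overline{B_1}.$
Lemma~\ref{l.local} for $B_2\Subset B_3$ gives a function $\alpha$ on $B_2,$
equal to $\rho+\Re\ell$ on $B_2\cap G_\delta,$ with $\sup|\ell|<\delta/2$ as
small as we please. On $B_1\cup G_\delta$ define
\[
\tilde\rho=\alpha\text{ on }B_1,\quad
\tilde\rho=\rho+\zeta\Re\ell\text{ on }G_\delta,\qquad
v=\tilde\rho-f-2\chi.
\]
Then
\begin{equation}
\tilde\rho\ge\min(\rho,f)-\delta,\qquad
|\tilde\rho-\rho|<\delta/2\text{ on }G_\delta.
\label{l.3}\end{equation}
It follows that $\{v\le-5\delta\}$ is contained in
$\supp\chi\cup\{\rho\le f-9\delta/2\}$ and is therefore compact. Near it $v$
is strictly psh. This is the hypothesis on $\chi$ except on
$\supp d\zeta\cap\{\rho\le f-4\delta\},$ a fixed compact subset of
$B_2\cap G_\delta,$ where it follows from Cauchy's estimates if $\ell$ is
small enough. Fix such an $\alpha.$ Then
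\[
\Omega=\{v<-5\delta\}=\Omega_1\cup\Omega_2,\quad
\Omega_1=\Omega\cap B_1,\ \Omega_2=\Omega\cap G_{4\delta},
\]
is Stein.

The function $\rho-\Re\ell$ on $B_2\cap G_\delta,$ with ceiling $f-2\delta,$
is a partial potential on $B_2.$ Applying Lemma~\ref{l.local} to it, for
$B_1\Subset B_2,$ gives functions $\beta_m\ge\min(\rho,f)-3\delta$ on $B_1$
with
\[
\tfrac12(\alpha+\beta_m)=\rho+\Re\ell'_m\text{ on }\Omega_1\cap\Omega_2,
\]
where the $\ell'_m$ are holomorphic and tend to zero. The difference map
$\cO(\Omega_1)\oplus\cO(\Omega_2)\longrightarrow\cO(\Omega_1\cap\Omega_2)$
is a surjection of Fr\'echet spaces, as $\Omega$ is Stein, so it is open.
Thus $\ell'_m=q_2-q_1,$ where $q_i\in\cO(\Omega_i)$ tends to zero locally
uniformly as $m\to\infty.$ Define a function on $\Omega$ by
\[
\gamma=\tfrac12(\alpha+\beta_m)+\Re q_1\text{ on }\Omega_1,\qquad
\gamma=\rho+\Re q_2\text{ on }\Omega_2.
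\]
It is continuous with values in $(-\infty,\infty],$ and $dd^c\gamma=\omega$
where it is finite.

Write $\{v\le-6\delta\}=Q_1\cup Q_2$ with $Q_i\subset\Omega_i$ compact. By
\eqref{l.3} we may arrange that $Q_2\supset\{\rho\le f-7\delta\}.$ Fix $m$ so
large that $|q_i|<\delta$ on $Q_i.$ Each of the two formulas for $\gamma$
then gives
\begin{equation}
\gamma\ge\tfrac12\big(\tilde\rho+\min(\rho,f)\big)-3\delta
\text{ on }\{v\le-6\delta\}.
\label{l.4}\end{equation}
Where $v=-6\delta$ we have $\tilde\rho=f+2\chi-6\delta,$ so
$\min(\rho,f)\ge f-7\delta$ by \eqref{l.3}, and hence
$\gamma>f+\chi-10\delta.$ Set $\rho'=\gamma$ on $\{v<-6\delta\}$ and
$\rho'=+\infty$ elsewhere. Then $\{\rho'\le f+\chi-10\delta\}$ is compact, as
required. By \eqref{l.3} and \eqref{l.4}, $\rho'\ge\min(\rho,f)-4\delta$
everywhere, while $|\rho'-\rho|<\delta$ on $\{\rho\le f-7\delta\}.$ These two
estimates give \eqref{l.2}.
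\end{proof}

\begin{proposition}\label{p.pot} Given $x_0\in X$ there is a continuous
function $\rho:X\longrightarrow(-\infty,\infty],$ finite at $x_0,$ which is
smooth and satisfies $dd^c\rho=\omega$ on $D=\{\rho<\infty\}.$ The set $D$ is
connected and Stein, and $S=X\setminus D$ is compact and pluripolar.
\end{proposition}

\begin{proof} Near $x_0$ there is a potential $\rho_0$ with a strict minimum,
of value $0,$ at $x_0.$ With a small constant ceiling $f_0=a>0$ it is a
partial potential on $X.$ Let $\chi_1,\dots,\chi_N$ be a partition of unity
subordinate to coordinate balls. Choose $c>0$ such that
$c\,dd^c\sum t_i\chi_i<\omega$ for all $t_i\in[0,2].$

Apply Lemma~\ref{l.raise} repeatedly, letting $\chi$ run cyclically through
the $c\chi_i,$ with $\delta=\delta_j$ at the $j$th step and
$\sum\delta_j<a/30.$ This is permissible since at each step $f+2\chi$ differs
by a constant from one of the functions $c\sum t_i\chi_i.$ We obtain partial
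potentials $(\rho_j,f_j)$ with $f_j\ge a/2.$ Each full cycle adds
$c\sum\chi_i=c$ to the ceiling, apart from the summable losses, so
$f_j\to\infty$ uniformly.

By \eqref{l.2} the sequence $\min(\rho_j,t)$ converges uniformly on $X$ for
each $t\in\mathbb R.$ The limits are the truncations $\min(\rho,t)$ of one
continuous function $\rho,$ and $\rho(x_0)\le7\sum\delta_j<a/2.$ On $D$ the
$\rho_j$ converge locally uniformly to $\rho,$ so $dd^c\rho=\omega$ there and
$\rho$ is a strictly psh exhaustion. If $p$ is a local potential on $X$ then
$p-\rho$ is continuous with values in $[-\infty,\infty)$ and pluriharmonic
where finite, hence psh. Thus $S$ is the polar set of the $\omega$-psh
function $-\rho,$ and a closed pluripolar set does not disconnect $X.$
\end{proof}

The current $\omega-dd^c\rho$ is closed, positive, in the class of $\omega$
and supported on $S.$ If $S$ is analytic, this class is therefore a real
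combination of divisor classes and $X$ is projective. In general $S$ is to
be compared with the sets without analytic structure found by Wermer
\cite{We}.

\section{Quantum spaces}\label{s.spaces}

Fix $\rho$ as in Proposition~\ref{p.pot}, normalized by $\min\rho=0,$ and set
$D_t=\{\rho<t\}.$ Instead of a growth condition at $S$ we impose a weighted
condition on a large sublevel set.

For each $T$ there is a constant $M(T)$ such that
$|s(x)|^2\le M(T)\int_{D_{T+1}}|s|^2dV$ for all $s\in\cO(D_{T+1})$ and all
$x$ with $\rho(x)=T.$ For large real $k$ choose integers $A=A(k)\ge3$ tending
to infinity so slowly that $M(A^4)\le e^k,$ and put
\[
T=A^4,\qquad\eta=A^{-2}.
\]
For $\phi$ continuous on $X$ consider the norms
\begin{equation}
\|s\|_\phi^2=\int_{D_T}|s|^2e^{-k(\rho+\phi)}dV,\qquad
\|s\|_*^2=\int_{D_{2T}}|s|^2e^{-k(1-\eta)\rho}dV.
\label{q.1}\end{equation}
Let $\cA_k$ be the Hilbert space of holomorphic functions on $D_{2T}$ with
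$\|s\|_*<\infty.$ By Montel's theorem the quadratic form $\|\cdot\|_0^2$ is
represented by a compact operator on $\cA_k.$

\begin{definition} The \emph{quantum space} $H_k\subset\cA_k$ is the sum of
the eigenspaces of this operator with eigenvalue at least $e^{-kA}.$ Its
dimension is $d_k,$ and $\Hilb_k(\phi)$ is the Hermitian form
$\|\cdot\|_\phi^2$ on it.
\end{definition}

The space $H_k$ does not depend on $\phi.$ If $h$ is a positive Hermitian
form on $H_k,$ with orthonormal basis $s_i,$ set
\begin{equation}
\FS_k(h)=\frac1k\log\sum_i|s_i|^2-\rho,\qquad
E_k(h)=-\frac1{kd_k}\log\frac{\det h}{\det\Hilb_k(0)}.
\label{q.2}\end{equation}
The Bergman function of $\phi$ is defined on $D_T$ by
\begin{equation}
B_{k,\phi}=\sup_{0\ne s\in H_k}\frac{|s|^2e^{-k(\rho+\phi)}}{\|s\|_\phi^2}
=e^{k(\FS_k(\Hilb_k(\phi))-\phi)},
\label{q.3}\end{equation}
and is extended by zero to $X.$

The first estimate says that elements of $H_k$ obey the maximum principle as
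if they were sections over the whole of $X.$

\begin{lemma}\label{l.max} Let $s_i\in H_k$ be finitely many functions, not
all zero, and $m=k^{-1}\log\sum\|s_i\|_0^2.$ The function
\begin{equation}
u=\max\Big(\frac1k\log\sum|s_i|^2-\rho,\ m-A\Big)\text{ on }D_T,\qquad
u=m-A\text{ on }X\setminus D_T,
\label{q.4}\end{equation}
is $\omega$-psh on $X.$ For each $\phi\in\CI(X)$ there is a constant $C$ such
that, for large $k$ and all such families,
\begin{equation}
u\le P\phi+\frac1k\log\Big(Ck^n\sum\|s_i\|_\phi^2\Big).
\label{q.5}\end{equation}
In particular $\sup u=m+O(k^{-1}\log k)$ and
\begin{equation}
B_{k,\phi}\le Ck^ne^{k(P\phi-\phi)}\text{ on }X.
\label{q.6}\end{equation}
\end{lemma}

\begin{proof} If $s\in H_k$ then, on $\{\rho=T\},$
\[
|s|^2e^{-k\rho}\le e^{k(1+(1-\eta)(T+1)-T)}\|s\|_*^2
\le e^{k(2-A^2+A)}\|s\|_0^2\le e^{-k(A+1)}\|s\|_0^2.
\]
So $u$ is constant near the boundary of $D_T,$ which proves the first
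statement.

Near any $x\in X,$ a local potential for $\omega_\phi$ is the sum of a
pluriharmonic function and a term which is $O(|z-x|^2),$ uniformly in $x.$
The sub-mean value inequality on balls of radius $k^{-1/2}$ therefore gives
\[
\sup_Xe^{k(u-\phi)}\le Ck^n\int_Xe^{k(u-\phi)}dV
\le Ck^n\Big(\sum\|s_i\|_\phi^2+e^{k(m-A-\inf\phi)}\int_XdV\Big).
\]
Since $e^{km}\le e^{k\sup\phi}\sum\|s_i\|_\phi^2,$ the second term is bounded
by a multiple of the first once $A\ge\sup\phi-\inf\phi.$ This is \eqref{q.5}
with $\phi$ in place of $P\phi,$ and \eqref{q.5} follows because $u$ is
$\omega$-psh. A single function $s$ gives \eqref{q.6}. The case $\phi=0$
gives the upper bound on $\sup u,$ and the lower bound follows from
$e^{km}\le\int e^{ku}dV.$
\end{proof}

The second estimate says that nothing is missing from $H_k$ over compact
subsets of $D.$ Let $\Pi$ be the orthogonal projection onto $H_k$ with
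respect to $\|\cdot\|_\phi.$

\begin{lemma}\label{l.gap} For $\phi\in\cK$ and $t>0$ there is a constant $C$
such that, for large $k,$
\begin{equation}
\|g-\Pi g\|_\phi^2\le\frac Ck\|\db g\|_\phi^2+e^{-k}\|g\|_\phi^2
\quad\forall\ g\in\CIc(D_t).
\label{q.7}\end{equation}
\end{lemma}

\begin{proof} Let $\kappa$ be a smooth convex function on $\mathbb R$ which
vanishes on $(-\infty,t]$ and has $\kappa'=1$ on $[t+1,\infty).$ For small
fixed $\epsilon>0$ the weight $\psi=\rho+\phi-\epsilon\kappa(\rho)$ satisfies
\[
dd^c\psi=\omega_\phi-\epsilon\kappa'(\rho)\omega
-\epsilon\kappa''(\rho)\,d\rho\wedge d^c\rho\ge\tfrac12\omega_\phi
\text{ on }D,
\]
since the last term has compact support. The Ricci form of $\omega$ is
bounded and $D$ is Stein. So for large $k$ the $L^2$ estimate of H\"ormander
and Demailly (\cite{De}) gives $w$ on $D$ with $\db w=\db g$ and
\[
\|w\|_\phi^2\le\int_D|w|^2e^{-k\psi}dV\le\frac Ck\|\db g\|_\phi^2.
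\]
Once $\eta\le\epsilon$ we have $\psi\le(1-\eta)\rho+C.$ Hence $s=g-w$ lies in
$\cA_k$ and $\|s\|_*^2\le e^{Ck}(\|g\|_\phi^2+\|\db g\|_\phi^2),$ with $C$
independent of $k.$ If $s'$ is the projection of $s$ onto $H_k$ in $\cA_k$
then $\|s-s'\|_0^2\le e^{-kA}\|s\|_*^2.$ Since $A\to\infty$ and
$\|g-\Pi g\|_\phi\le\|w\|_\phi+\|s-s'\|_\phi,$ the estimate follows.
\end{proof}

\section{Star products}

For $\phi\in\cK$ and a function $a,$ let $T_a=\Pi a\Pi,$ acting on $H_k.$

\begin{theorem}\label{t.star} Let $(X,\omega)$ be any compact connected
K\"ahler manifold. Then $d_k=(1+o(1))k^n\int_X\omega^n/n!$ as $k\to\infty$
through real values. For every $\phi\in\cK$ there is an expansion in
$\CI(D),$
\begin{equation}
B_{k,\phi}\sim\sum_{j\ge0}k^{n-j}b_j,\quad b_j\in\CI(X),\
b_0=\omega_\phi^n/\omega^n,
\label{s.1}\end{equation}
and in particular $\FS_k(\Hilb_k(\phi))\to\phi$ in $\CI(D).$ For
$a,b\in\CIc(D)$ and every $N,$
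\begin{equation}
\Big\|T_aT_b-\sum_{j<N}k^{-j}T_{C_j(a,b)}\Big\|=O(k^{-N}),\qquad
\Tr T_a\sim\sum_{j\ge0}k^{n-j}\int_Xab_j\,dV.
\label{s.2}\end{equation}
Here the $b_j$ and the $C_j$ are given by the same local formulas in
$\omega_\phi$ and $dV$ as in the integral case, so the $C_j$ are the
coefficients of the Berezin-Toeplitz star product of $\omega_\phi$ on $X.$
\end{theorem}

\begin{proof} We use the local construction of Berman, Berndtsson and
Sj\"ostrand \cite{BBS}, which applies to any smooth strictly psh weight, here
$\rho+\phi,$ and to real $k.$ For a compact set $Q\subset D$ and any $N$ it
provides functions $g_y,$ $y\in Q,$ supported in a fixed compact subset of
$D.$ Each is the product of a cut-off near $y,$ the exponential of $k$ times
an almost holomorphic extension of the weight, and a finite symbol expansion.
After normalization by the factor $e^{-k(\rho+\phi)(y)/2}$ they satisfy,
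uniformly in $y,$
\begin{equation}
\begin{gathered}
\big|s(y)e^{-k(\rho+\phi)(y)/2}-\langle s,g_y\rangle_\phi\big|
\le Ck^{-N}\|s\|_\phi\quad\forall\ s\in\cO(D_T),\\
|\db g_y|e^{-k(\rho+\phi)/2}\le Ck^{-N},\qquad\|g_y\|_\phi\le Ck^n.
\end{gathered}
\label{s.3}\end{equation}
Let $K_y\in H_k$ represent the functional
$s\longmapsto s(y)e^{-k(\rho+\phi)(y)/2}.$ The first line of \eqref{s.3} says
that $\|K_y-\Pi g_y\|_\phi\le Ck^{-N}.$ The second line and
Lemma~\ref{l.gap} give the same bound for $\Pi g_y-g_y.$ Thus
\begin{equation}
\|K_y-g_y\|_\phi\le Ck^{-N},\quad y\in Q.
\label{s.4}\end{equation}
Interior estimates for $\db$ on balls of radius $1/k$ turn this into a
pointwise bound on compact subsets of $D,$ with the loss of a fixed power of
$k.$ Evaluating at $y$ gives \eqref{s.1} uniformly on $Q.$ By Cauchy's
estimates each derivative of $B_{k,\phi}$ is polynomially bounded in $k$ on
compact sets, so by interpolation the expansion holds with all derivatives.

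By \eqref{s.4}, for $a\in\CIc(D)$ the operators $\Pi a$ and $a\Pi$ agree with
those formed from the local kernel, up to $O(k^{-N})$ in Hilbert-Schmidt
norm. In each term of the composition formula in \eqref{s.2} every factor
$\Pi$ is adjacent to a function of compact support in $D.$ So that formula
reduces to the same one for the local kernels, which is the local
computation of the integral case (\cite[Chapter 7]{MM}). The trace formula
follows from $\Tr T_a=\int aB_{k,\phi}dV.$

Finally $k^{-n}B_{k,0}$ is bounded on $X,$ by \eqref{q.6}, and tends to $1$
off the null set $S.$ Its integral is $k^{-n}d_k.$
\end{proof}

Since $x_0$ in Proposition~\ref{p.pot} is arbitrary, $X$ is covered by
finitely many sets $D$ on which the star product is realized in this way.

\section{Mabuchi geometry}

The next results are global, and $S$ does not appear in the limits. The
first proof follows \cite{Be2} and \cite{BB}.

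\begin{theorem}\label{t.energy} For every continuous function $\phi$ on $X,$
\begin{equation}
\FS_k(\Hilb_k(\phi))\longrightarrow P\phi\text{ locally uniformly on }D,
\qquad E_k(\Hilb_k(\phi))\longrightarrow E(P\phi).
\label{m.1}\end{equation}
If $\phi$ is smooth then $d_k^{-1}B_{k,\phi}dV\to\MA(P\phi)$ in total
variation on $X.$
\end{theorem}

\begin{proof} All four quantities in \eqref{m.1} increase with $\phi$ and
commute with the addition of constants. They are therefore Lipschitz for the
supremum norm, with constant $1,$ and we may assume $\phi$ smooth. The upper
bound $\FS_k(\Hilb_k(\phi))\le P\phi+o(1)$ on $D_T$ is \eqref{q.6}. For the
lower bound take $\phi'\in\cK$ with $P\phi-\epsilon\le\phi'\le\phi$ and apply
Theorem~\ref{t.star} to $\phi'.$

Berman's local Morse inequality \cite{Be1}, in degree $0,$ uses only that the
functions concerned are holomorphic near the given point. It shows that at
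each point of $D,$ $\limsup k^{-n}B_{k,\phi}$ is at most
$\omega_\phi^n/\omega^n$ if $\omega_\phi>0$ there, and is zero otherwise. On
$\{P\phi=\phi\}$ we have $\omega_\phi\ge0.$ Together with \eqref{q.6} this
shows that $k^{-n}B_{k,\phi}$ is uniformly bounded and
\[
\limsup_{k\to\infty}k^{-n}B_{k,\phi}\le
F=\mathbf 1_{\{P\phi=\phi\}}\omega_\phi^n/\omega^n.
\]
Hence $(k^{-n}B_{k,\phi}-F)_+\to0$ in $L^1.$ By Theorem~\ref{t.star} and
\eqref{p.2},
\[
\int k^{-n}B_{k,\phi}dV=k^{-n}d_k\longrightarrow\int dV=\int F\,dV,
\]
so $k^{-n}B_{k,\phi}\to F$ in $L^1.$ This is the last statement.
Differentiating the determinant and using \eqref{p.2} again,
\[
E_k(\Hilb_k(\phi))=\int_0^1\!\int_X\phi\,\frac{B_{k,t\phi}}{d_k}\,dV\,dt
\longrightarrow\int_0^1\!\int_X\phi\,\MA(P(t\phi))\,dt=E(P\phi).\qedhere
\]
\end{proof}

Given $\phi_0,\phi_1\in\cK,$ choose a basis $e_i$ of $H_k$ which is
orthonormal for $h_0=\Hilb_k(\phi_0)$ and orthogonal for
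$h_1=\Hilb_k(\phi_1),$ and write $h_1(e_i)=e^{-k\lambda_i}.$ The geodesic
$h_t$ between these forms is diagonal in this basis, with
$h_t(e_i)=e^{-kt\lambda_i}.$ Their normalized $L^p$ distance is
$(d_k^{-1}\sum|\lambda_i|^p)^{1/p}.$

\begin{theorem}\label{t.geod} For all $\phi_0,\phi_1\in\cK,$
\begin{equation}
\frac1{d_k}\sum_i\delta_{\lambda_i}\longrightarrow\nu(\phi_0,\phi_1)
\text{ weakly},
\label{m.2}\end{equation}
and for $1\le p<\infty$ the normalized $L^p$ distance from $\Hilb_k(\phi_0)$
to $\Hilb_k(\phi_1)$ converges to the $L^p$ Mabuchi distance from $\phi_0$ to
$\phi_1.$ Moreover $\FS_k(h_t)$ converges to the weak geodesic $\phi_t,$
uniformly on compact subsets of $[0,1]\times D.$
\end{theorem}

\begin{proof} We recover the spectrum from determinants by truncation, as do
Chen and Maclean \cite{CM}. Let $R=\sup|\phi_1-\phi_0|,$ so that
$|\lambda_i|\le R,$ and put $\psi_\tau=\min(\phi_0,\phi_1-\tau).$ Directly
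from \eqref{q.1},
\[
\tfrac12(h_0+e^{k\tau}h_1)\le\Hilb_k(\psi_\tau)\le h_0+e^{k\tau}h_1.
\]
So $\Hilb_k(\psi_\tau)$ is within a factor $2$ of the diagonal form with
entries $e^{k(\tau-\lambda_i)_+}.$ Taking determinants,
\[
\frac1{d_k}\sum_i(\tau-\lambda_i)_+=E_k(h_0)-E_k(\Hilb_k(\psi_\tau))+O(1/k).
\]
By Theorem~\ref{t.energy} and \eqref{p.4} this converges to
$\int(\tau-\lambda)_+d\nu.$ Two distributional derivatives in $\tau$ give
\eqref{m.2}. The moments converge since the supports are uniformly bounded.

For $0\le t\le1$ and $|\lambda|\le R$ the maximum of
$t\tau-(\tau-\lambda)_+$ over $|\tau|\le R$ is $t\lambda.$ Replacing the sums
in \eqref{q.2} by their largest terms therefore gives
\[
\FS_k(h_t)=\sup_{|\tau|\le R}\big(t\tau+\FS_k(\Hilb_k(\psi_\tau))\big)
+O(k^{-1}\log d_k).
\]
The convergence of $\FS_k(\Hilb_k(\psi_\tau))$ to $P\psi_\tau$ is uniform in
$\tau\in[-R,R],$ by the Lipschitz bound. In \eqref{p.3} the supremum may also
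be restricted to this interval, since $P\psi_\tau$ is $\phi_0$ for
$\tau\le-R$ and $\phi_1-\tau$ for $\tau\ge R.$
\end{proof}

Inequalities for eigenvalues can now be transferred to any K\"ahler class.
For example the three velocity distributions of a geodesic triangle obey the
limiting form of Horn's inequalities, in the following sense.

\begin{corollary} For $\phi_0,\phi_1,\phi_2\in\cK$ there are sequences of
Hermitian matrices $M_k$ and $M'_k,$ of bounded norm, such that the
normalized spectral measures of $M_k,$ $M'_k$ and $M_k+M'_k$ converge to
$\nu(\phi_0,\phi_1),$ $\nu(\phi_1,\phi_2)$ and $\nu(\phi_0,\phi_2).$
\end{corollary}

\begin{proof} Choose orthonormal bases for the three forms $\Hilb_k(\phi_j).$
One transition matrix is the product of the other two. For each of them the
logarithms of the singular values are $k/2$ times the corresponding
$\lambda_i.$ By Klyachko's theorem \cite{Kl} the triples of logarithmic
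singular values of two matrices and their product are the triples of spectra
of two Hermitian matrices and their sum. Now apply \eqref{m.2}.
\end{proof}

\section{Balanced metrics}

Let $\mu$ be a smooth positive probability measure on $X.$ For a sequence
$t_k\to\infty,$ with $t_k\le T,$ let $\mu_k$ be its restriction to $D_{t_k},$
normalized to have mass $1.$ Following \cite{Do}, a positive Hermitian form
on $H_k$ is \emph{balanced} if an orthonormal basis satisfies
\begin{equation}
\int\frac{s_i\overline{s_j}}{\sum_l|s_l|^2}\,d\mu_k=\frac{\delta_{ij}}{d_k}.
\label{b.1}\end{equation}
This is the equation for a critical point of
\[
F_k(h)=E_k(h)-\int\FS_k(h)\,d\mu_k.
\]
The function $F_k$ is invariant under scaling and concave along geodesics, so
the balanced forms are its maximizers.

\begin{theorem}\label{t.bal} If $t_k$ tends to infinity sufficiently slowly
then balanced forms exist for all large $k.$ If $h_k$ are any such forms,
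scaled so that $\int\FS_k(h_k)\,d\mu_k=0,$ then $\FS_k(h_k)$ converges in
$L^1_{\mathrm{loc}}(D)$ to the solution $\phi_\mu\in\cK$ of
\begin{equation}
\MA(\phi_\mu)=\mu,\quad\int_X\phi_\mu\,d\mu=0.
\label{b.2}\end{equation}
\end{theorem}

\begin{proof} We first show that the truncation in \eqref{q.4} is negligible.
Consider families as in Lemma~\ref{l.max} with $m=0,$ and write
$v=k^{-1}\log\sum|s_i|^2-\rho$ for the untruncated function. We claim that
for fixed $t,$ uniformly over such families,
\begin{equation}
\int_{D_t}|u-v|\,d\mu\longrightarrow0\text{ as }k\to\infty.
\label{b.3}\end{equation}
Take any sequence of families with $k\to\infty.$ Since $\sup u\to0,$ a
subsequence of the $u$ converges in $L^1(X)$ to an $\omega$-psh function. As
$v=u$ wherever $u>-A,$ the $v$ converge in measure to the same limit. On each
connected relatively compact open subset of $D$ they are eventually
$\omega$-psh and uniformly bounded above, so they converge in
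$L^1_{\mathrm{loc}}(D).$ This proves \eqref{b.3}.

Choose $t_k$ so that \eqref{b.3} remains true, uniformly, with $t=t_k.$ The
functions $u$ lie in a compact subset of $L^1(X),$ so
\begin{equation}
\int v\,d\mu_k=\int_Xu\,d\mu+o(1),
\label{b.4}\end{equation}
uniformly, and these integrals are uniformly bounded.

Diagonalize a form $h$ as $h(e_i)=e^{-k\lambda_i},$ in a basis orthonormal
for $\Hilb_k(0),$ with $\lambda_1$ the largest of the $\lambda_i.$ Then
$\FS_k(h)\ge\lambda_1+k^{-1}\log|e_1|^2-\rho.$ Applying \eqref{b.4} to the
single function $e_1$ gives
$F_k(h)\le C-d_k^{-1}\sum(\lambda_1-\lambda_i).$ Thus $-F_k$ is proper modulo
scaling and maximizers exist.

The rest is the variational argument of \cite{BBGZ}. Scale maximizers $h_k$
so that $m=0$ for an orthonormal basis, and let $u_k$ be the corresponding
functions \eqref{q.4}. Pass to a subsequence along which $u_k\to u_\infty$ in
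$L^1(X).$ If $\phi$ is smooth and $\phi>u_\infty$ then $u_k\le\phi$ for large
$k,$ by Hartogs' lemma. The trace of $\Hilb_k(\phi)$ relative to $h_k$ is then
\[
\int_{D_T}e^{k(\FS_k(h_k)-\phi)}dV\le\int_XdV\le d_k.
\]
Its relative determinant is therefore at most $1,$ that is,
$E_k(h_k)\le E_k(\Hilb_k(\phi)).$ Apply Theorem~\ref{t.energy} and let $\phi$
decrease to $u_\infty.$ With \eqref{b.4} this gives
\[
\limsup F_k(h_k)\le E(u_\infty)-\int u_\infty\,d\mu.
\]
On the other hand, by \eqref{q.6} and Theorem~\ref{t.energy},
\[
\liminf F_k(h_k)\ge\liminf F_k(\Hilb_k(\phi_\mu))\ge
E(\phi_\mu)-\int\phi_\mu\,d\mu.
\]
So $u_\infty$ maximizes $E(u)-\int u\,d\mu$ and differs from $\phi_\mu$ by a
constant. By \eqref{b.3} and \eqref{b.4},
$\FS_k(h_k)-\int\FS_k(h_k)\,d\mu_k\to\phi_\mu$ in $L^1_{\mathrm{loc}}(D)$
along the subsequence. The limit does not depend on the subsequence, so the
theorem follows.
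\end{proof}

In particular the Ricci-flat metric in any K\"ahler class on any K3 surface,
even a surface which contains no curves, is a weak limit on $D$ of rescaled
Fubini-Study metrics pulled back by holomorphic maps satisfying the finite
system of equations \eqref{b.1}.

\end{document}
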